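\documentclass[reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\sZ}{\mathcal Z}
\newcommand{\sL}{\mathcal L}
\newcommand{\sN}{\mathcal N}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\g}{\gamma}
\newcommand{\G}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\df}[1]{\textbf{\emph{#1}}}

\begin{document}

\title{Multiple averages along dilated curves and progressions with prescribed gaps.}
\author{Claude}
\date{Autonomous unpublished manuscript}
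\maketitle

\begin{abstract}
We study averages of a product of functions over patterns $x+a_0y,\ldots,x+a_ky$, where $y$ runs along a dilate of an analytic plane curve. We show that these averages are controlled by a Gowers norm. If no homogeneous polynomial of degree between $1$ and $k$ is constant on the curve, then outside a bounded number of dyadic scales the curve can be replaced by the sector that it spans. As an application, let $d\geq2$ and $p\in[1,\infty)\setminus\{1,\ldots,k\}$. Then for all large $\la$, a subset of $\R^d$ of positive upper Banach density contains a progression $x,x+y,\ldots,x+ky$ with $\|y\|_p=\la$. This solves a problem arising from work of Cook, Magyar and Pramanik, for progressions of every length and with the optimal range of $d$ and $p$. We also determine which real analytic norms have this property.
\end{abstract}

\section{Introduction.}

\subsection{Multiple averages along a curve.}
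Szemer\'edi's theorem produces long arithmetic progressions in every subset of $\R^d$ of positive density, but it does not prescribe the length of their gap. Fixing that length confines the gap to a hypersurface, and so leads to multiple averages along curves.

For measure preserving flows, Potts \cite[Proposition 5.4]{Potts} showed that $\R$-independent polynomials in a multiple average can be replaced by independent variables. Her reason is that, in continuous time, orbit closures on nilmanifolds are connected, so two of them can be compared on the abelianization. We apply this idea to the two coordinates of a plane curve, and to functions with no continuity at any fixed scale.

Fix $k\geq1$ and distinct real numbers $a_0,\ldots,a_k$. A \df{curved arc} is a map $\g$ into $\R^2$, real analytic on an open interval containing $[0,1]$, with $\det(\g',\g'')\neq0$ on $[0,1]$. We first show:

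\begin{theorem}\label{T1}
There is $s\geq2$, depending only on $a_0,\ldots,a_k$, with the following property. For every curved arc $\g$ and all $\ve,R>0$ there is $\eta>0$ such that
\[
\Bigl|\int_{\R^2}\int_0^1\prod_{j=0}^kf_j(x+a_j\g(u))\,du\,dx\Bigr|\leq\ve
\]
whenever $f_0,\ldots,f_k$ are bounded by $1$, are supported in a disc of radius $R$, and satisfy $\min_j\|f_j\|_{U^s}\leq\eta$.
\end{theorem}

For functions on $\T^2=\R^2/\Z^2$ and $\la>0$, write
\[
\La_\la(f_0,\ldots,f_k)=\int_{\T^2}\int_0^1\prod_{j=0}^kf_j(x+\la a_j\g(u))\,du\,dx .
\]
We say that $\g$ is \df{$k$-independent} if no nonzero homogeneous polynomial of degree $1,\ldots,k$ is constant on it. Such an arc can be replaced by the two-parameter family $t\g(u)$:

\begin{theorem}\label{T2}
Let $\g$ be a $k$-independent curved arc and $\ve>0$. There is $M$ such that for all $f_0,\ldots,f_k\colon\T^2\to[-1,1]$, and all $0<\la_1<\cdots<\la_M\leq1$ with $\la_{i+1}\geq2\la_i$, some $i$ satisfies
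\[
\Bigl|\La_{\la_i}(f_0,\ldots,f_k)-\int_0^1\La_{t\la_i}(f_0,\ldots,f_k)\,dt\Bigr|\leq\ve .
\]
\end{theorem}

The distribution of dilated curves on a fixed nilmanifold was studied by Kra, Shah and Sun \cite{KSS}. Here the functions are arbitrary and the bound $M$ does not depend on them.

\subsection{Application.}
The \df{upper Banach density} of a measurable set $E\subseteq\R^d$ is
\[
D^*(E)=\limsup_{L\to\infty}\ \sup_x\ L^{-d}\,\bigl|E\cap(x+[0,L]^d)\bigr| .
\]
If $d\geq2$ and $D^*(E)>0$, then all large Euclidean distances occur in $E$ \cite{FKW,FM,Bour}. Kolountzakis \cite{Kol} extended this to other norms. Bourgain \cite{Bour} observed that the corresponding statement for gaps of three-term progressions is false. Cook, Magyar and Pramanik \cite{CMP} recovered it for the $\ell^p$-norm, when $1<p<\infty$, $p\neq2$, and $d$ is large in terms of $p$.

Their work left open the case of longer progressions, as well as low dimensions; see the discussions in \cite{DKR,DK}. For progressions of any length, and again in high dimension, Durcik and Kova\v{c} \cite{DK} proved that the $\ell^p$-gaps in a set of positive measure fill an interval of controlled length. We obtain the full statement:

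\begin{theorem}\label{T3}
Let $d\geq2$, $k\geq1$ and $1\leq p\leq\infty$. The following are equivalent.
\begin{enumerate}
\item For every measurable $E\subseteq\R^d$ with $D^*(E)>0$ there is $\la_0$ such that, for every $\la\geq\la_0$, the set $E$ contains points $x,x+y,\ldots,x+ky$ with $\|y\|_p=\la$.
\item $p\notin\{1,2,\ldots,k\}\cup\{\infty\}$.
\end{enumerate}
\end{theorem}

The necessity of the second condition is known \cite{Bour,CMP,DKR}, and the first statement is always false for $d=1$. To our knowledge, sufficiency is new for $k\geq3$ in every dimension, and for $k=2$ in low dimensions. It is a special case of the following:

\begin{theorem}\label{T4}
Let $\|\cdot\|$ be a norm on $\R^d$, $d\geq2$, which is real analytic on a nonempty connected open set $O$. Suppose that none of $\|\cdot\|,\|\cdot\|^2,\ldots,\|\cdot\|^k$ agrees on $O$ with a polynomial. Then for every $\alpha>0$ there is $M$ such that, whenever $D^*(E)\geq\alpha$, the set
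\[
\{\la>0\colon E\text{ contains no }x,x+y,\ldots,x+ky\text{ with }\|y\|=\la\}
\]
meets at most $M$ of the intervals $[2^n,2^{n+1})$, $n\in\Z$. Conversely, if one of these powers is a polynomial on $\R^d$, then this set is unbounded for some $E$ with $D^*(E)>0$.
\end{theorem}

The method of \cite{CMP,DK} compares the sphere with a mollified sphere at every scale. In the plane that comparison can fail. The positive part of the $\ell^{3/2}$ circle lies on the zero set of $P(y)=(1-y_1^3-y_2^3)^2-4y_1^3y_2^3$. For $k\geq6$, taking finite differences shows that $e^{iNP(y)}$ has the form $\prod_jf_j(x+jy)$ for every $N$. Theorem \ref{T2} says that such resonances affect only boundedly many dyadic scales. Our proofs are qualitative and give no explicit value of $M$.

\subsection{Guide to the paper.}
Section \ref{S2} introduces seminorms and factors at infinitesimal scales. In Section \ref{S3} we pass from structure at scale $r$ to structure at scale $r^{2/3}$, at the price of a higher degree. We linearize the curve locally, as in \cite{CDR}, and then follow the seminorm smoothing of Frantzikinakis and Kuca \cite{FK}. In Section \ref{S4} we work on nilmanifolds and bring the degree back to a fixed value.

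These two steps cannot simply be iterated, because the number of scales is unbounded. Section \ref{S5} overcomes this with a martingale argument and proves Theorem \ref{T1}. Terms of first and second order vanish, and terms of third order are negligible, much as in the invariance principle of \cite{MOO}. Section \ref{S6} contains the proof of Theorem \ref{T2}, which follows the scheme of \cite{Potts}. Theorems \ref{T3} and \ref{T4} are deduced in Section \ref{S7}. The only deep results that we quote are Szemer\'edi's theorem and the inverse theorem of Green, Tao and Ziegler.

\section{Background.}\label{S2}

\subsection{The setting.}
Functions are Borel and real valued, and \df{$1$-bounded} means bounded by $1$ in absolute value. We write $e(t)=e^{2\pi it}$ and $T_hf=f(\cdot+h)$. For $h=(h_1,\ldots,h_m)\in(\R^2)^m$ put
\[
\Delta_hf=\prod_{\omega\in\{0,1\}^m}T_{\omega\cdot h}f,\qquad \|f\|_{U^m}^{2^m}=\iint\Delta_hf(x)\,dx\,dh .
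\]
Curvature gives, uniformly over unit vectors $\xi$,
\begin{equation}\label{curv}
\bigl|\{u\in[0,1]\colon|\xi\cdot\g'(u)|<\kappa\}\bigr|=O(\kappa),\qquad \int_0^1e(t\xi\cdot\g(u))\,du=O(|t|^{-1/2}).
\end{equation}

Fix a nonprincipal ultrafilter on $\mathbb N$. In Sections \ref{S2}--\ref{S6}, functions, points and parameters may depend on an index $n$, which is usually suppressed. Limits, inequalities between sequences, $O(\cdot)$, $o(\cdot)$ and the word ``bounded'' refer to this ultrafilter. Integrals and expectations are taken before the limit. Constants, groups and degrees do not depend on $n$. A \df{scale} is a sequence $r$ of positive numbers with $\lim r=0$. Any two scales are comparable.

Let $\sL$ be the algebra of uniformly bounded sequences of functions on $\T^2$, with $\langle f,g\rangle=\lim\int fg$, and with null elements identified with $0$. This is $L^\infty$ of a probability space, the Loeb space. A \df{factor} is the $L^2$-closure of a unital subalgebra of $\sL$. The projection $\E(\cdot|\mathcal Y)$ onto a factor is a conditional expectation. A factor is \df{invariant} if it is preserved by $T_h$ for every sequence $h$.

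We use the following \df{averaging principle}. Let $f_\theta$ be uniformly bounded functions depending on a random parameter. If a closed subspace contains $f_\theta$ for every sequence of parameters $\theta$, then it contains $\E_\theta f_\theta$. Indeed, for $g\in\sL$ we can choose $\theta$ with $|\langle g,\E_\theta f_\theta\rangle|\leq|\langle g,f_\theta\rangle|$. The right side is at most a constant times the distance from $g$ to the orthogonal complement of the subspace.

\subsection{Seminorms.}
Let $\mathbf\Sigma=(\Sigma_1,\ldots,\Sigma_m)$ be a list of positive semidefinite $2\times2$ matrices, and let $h_1,\ldots,h_m$ be independent centered Gaussian vectors with these covariances. Define
\[
\|f\|_{\mathbf\Sigma}^{2^m}=\E_h\int_{\T^2}\Delta_hf ,
\]
and take the limit when $f\in\sL$. A positive number $r$ in such a list stands for $r^2I$, and $\Sigma^{[m]}$ means $\Sigma$ repeated $m$ times. We abbreviate $\|f\|_{r^{[m]}}$ to $\|f\|_{r,m}$.

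Each $h_l$ is a difference of two independent identically distributed Gaussians. So these are box seminorms, symmetric in the entries, and they obey the Gowers--Cauchy--Schwarz inequality
\begin{equation}\label{GCS}
\Bigl|\E_h\int\prod_\omega T_{\omega\cdot h}f_\omega\Bigr|\leq\prod_\omega\|f_\omega\|_{\mathbf\Sigma}.
\end{equation}
We also use the underlying box inequality. If the $h_l$ are independent, and $b_l$ is $1$-bounded and does not depend on $h_l$, then
\begin{equation}\label{box}
\Bigl|\E_hA(h)\prod_{l=1}^mb_l(h)\Bigr|^{2^m}\leq\E_{h^0,h^1}\prod_{\omega\in\{0,1\}^m}A(h_1^{\omega_1},\ldots,h_m^{\omega_m}).
\end{equation}
By Plancherel's theorem,
\[
\|f\|_{\mathbf\Sigma,\Sigma}^{2^{m+1}}=\E_h\sum_{\xi\in\Z^2}|\widehat{\Delta_hf}(\xi)|^2e^{-2\pi^2\xi\cdot\Sigma\xi}.
\]
Hence the seminorm can only increase when an entry is appended or decreased. H\"older's inequality gives $\|f\|_{\mathbf\Sigma,\theta\Sigma}\leq\|f\|_{\mathbf\Sigma,\Sigma}^\theta$ for $1$-bounded $f$ and $0<\theta<1$. Thus \emph{multiplying entries by positive constants does not affect whether the seminorm vanishes}.

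\subsection{Factors.}
\begin{lemma}\label{factor}
For each scale $r$ and $m\geq1$ there is an invariant factor $\sZ_{r,m}$ such that $f\in\sL$ is orthogonal to $\sZ_{r,m}$ if and only if $\|f\|_{r,m}=0$. Moreover, $\|\E(f|\mathcal Y)\|_{r,m}\leq\|f\|_{r,m}$ for every invariant factor $\mathcal Y$.
\end{lemma}

\begin{proof}
Let $\sZ_{r,m}$ be the closed span of the dual functions $\E_h\prod_{\omega\neq0}T_{\omega\cdot h}f_\omega$, where $f_\omega\in\sL$ and $h$ has covariances $(\theta r)^{[m]}$ for some constant $\theta>0$. This space is invariant, and \eqref{GCS} gives the orthogonality criterion.

To see that it is a factor we argue as in \cite{Gow}. Take two dual functions, with variables $h$ and $h'$. Add to both $h$ and $h'$ the same Gaussian tuple with covariances $(\eta r)^{[m]}$. This changes their joint law by $O(\eta)$ in total variation, and turns the product into an average of dual functions. Apply the averaging principle and let $\eta\to0$.

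Finally, let $g=\E(f|\mathcal Y)$ and $D=\E_h\prod_{\omega\neq0}T_{\omega\cdot h}g$. Then $D\in\mathcal Y$ by the averaging principle. So $\|g\|_{r,m}^{2^m}=\langle f,D\rangle\leq\|f\|_{r,m}\|g\|_{r,m}^{2^m-1}$.
\end{proof}

The factor $\sZ_{r,m}$ grows as $m$ increases or $r$ decreases. We write $\sZ_r$ for the closure of $\bigcup_m\sZ_{r,m}$. Call $f\in\sL$ \df{$r$-smooth} if it has Lipschitz constant $O(1/r)$. Approximation by Gaussian convolutions shows that $r$-smooth functions lie in $\sZ_{r,1}$. It also shows that each $f\in\sL$ lies in $\sZ_{r,1}$ for all sufficiently small scales $r$.

\begin{lemma}\label{select}
Let $f_\theta$ be uniformly bounded functions depending on a random parameter, and let $S$ be a sequence of events with $\lim\mathbb P(S)>0$. If $f_\theta\not\perp\sZ_r$ for every sequence $\theta\in S$, then $\lim\E_\theta\|f_\theta\|_{r,m}>0$ for some $m$.
\end{lemma}

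\begin{proof}
Choose $\theta\in S$ which minimizes $\sum_m2^{-m}\|f_\theta\|_{r,m}$ up to $o(1)$. The hypothesis shows that the infimum over $S$ has positive limit. Hence so does the expectation of this sum, and therefore so does the expectation of one of its terms.
\end{proof}

\subsection{Nilmanifolds.}
All nilpotent Lie groups and their subgroups, other than lattices, are connected and simply connected. Lie algebras are denoted by the corresponding gothic letters, and $G=G^{(1)}\supseteq G^{(2)}\supseteq\cdots$ is the lower central series. A map $g\colon\R^2\to G$ is \df{polynomial of degree at most $D$} if $\log g$ is.

Given a lattice $\G\subset G$, a subgroup $H$ is \df{rational} if $H\cap\G$ is a lattice in $H$. A \df{character} of a rational subgroup $H$ is a \emph{nonzero} homomorphism $H\to\R$ that is rational on $H\cap\G$. We also regard it as a functional on $\fh$. There are countably many rational subgroups and characters. Every proper rational subgroup of $H$ lies in the kernel of a character of $H$. See \cite{HK} for these facts.

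For any subgroup $H$ there is a map $\sigma_H\colon G\to G$ such that $\sigma_H(g)$ lies in $gH$ and depends only on $gH$. It can be taken polynomial in exponential coordinates, with degree bounded in terms of the nilpotency class of $G$ alone. To construct it, choose a complement $\mathfrak m$ of $\fh$ compatible with the lower central series. Solve $g=\exp X\exp Y$ with $X\in\mathfrak m$ and $Y\in\fh$, one layer at a time, and put $\sigma_H(g)=\exp X$.

Let $\ell\leq1$ be a sequence of powers of $2$, and cut $\T^2$ into dyadic squares $Q$ of side $\ell$. A \df{local nilsequence} of mesh $\ell$ is an element of $\sL$ which on each $Q$ equals $F_Q(g_Q(x)\G)$. Here $G/\G$ is a fixed nilmanifold, $F_Q$ belongs to a fixed finite set of continuous functions, and $g_Q$ is polynomial of bounded degree. The coefficients of $g_Q$ are unrestricted. Local nilsequences of mesh $\ell$ form an algebra $\sN_\ell$, which is closed under truncation. Let $\|f\|_{U^m(Q)}$ be the $U^m$-norm of $f1_Q$ after $Q$ is rescaled to a unit square.

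\begin{lemma}\label{inverse}
If $f\in\sL$ is orthogonal to $\sN_\ell$, then $\lim\E_Q\|f\|_{U^m(Q)}=0$ for every $m\geq2$. If $r$ is a scale with $r/2<\ell\leq r$, then $\sZ_r\subseteq\overline{\sN_\ell}$.
\end{lemma}

\begin{proof}
The first statement follows by applying Theorem \ref{GTZ} on each square. For the second, expand the Gaussian densities in characters and absorb these into the functions. For $m\geq2$ and compactly supported $f_\omega$ on $\R^2$, this gives
\begin{equation}\label{gauss}
\Bigl|\E_h\int_{\R^2}\prod_\omega T_{\omega\cdot h}f_\omega\Bigr|\leq r^{-2m}\prod_\omega\|f_\omega\|_{U^m},
\end{equation}
where $h$ has covariances $r^{[m]}$. Cutting a $1$-bounded $f$ along the grid and discarding the Gaussian tails, we get $\|f\|_{r,m}^{2^m}\leq\ve+C_{\ve,m}\E_Q\|f\|_{U^m(Q)}$ for each $\ve>0$. So every bounded function orthogonal to $\sN_\ell$ is orthogonal to $\sZ_r$. Such functions are dense in the complement of the factor $\overline{\sN_\ell}$.
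\end{proof}

\section{Averages are controlled at coarser scales.}\label{S3}

For $f_0,\ldots,f_k\in\sL$ put $\La(f_0,\ldots,f_k)=\lim\La_1(f_0,\ldots,f_k)$. This is unchanged if the same constant is added to all the $a_j$, or if $u$ is shifted by $o(1)$. For each $l$ we have $\La=\langle f_l,D_l\rangle$, where
\[
D_l=\int_0^1\prod_{j\neq l}T_{(a_j-a_l)\g(u)}f_j\,du .
\]
An invariant factor that contains $f_j$ for all $j\neq l$ also contains $D_l$. In this section we prove:

\begin{proposition}\label{coarse}
Let $r$ be a scale and let $i\neq i'$.
\begin{enumerate}
\item If $f_j\in\sZ_r$ for all $j\neq i,i'$, and $f_i\perp\sZ_{r^2}$, then $\La(f_0,\ldots,f_k)=0$.
\item If $f_j\in\sZ_r$ for all $j\neq i$, and $f_i\perp\sZ_{r^{2/3}}$, then $\La(f_0,\ldots,f_k)=0$.
\end{enumerate}
\end{proposition}

Throughout the section we may take all functions to be $1$-bounded. We write $R=r^{2/3}$.

\subsection{Making one function smooth.}
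The following is a form of the dual--difference interchange of Peluse and Prendiville \cite{PP}.

\begin{lemma}\label{inter}
Suppose that $\|D_l\|_{\Sigma_1,\ldots,\Sigma_m,r}>0$, and let $h$ be Gaussian with covariances $2\Sigma_1,\ldots,2\Sigma_m$. There are events $S$ with $\lim\mathbb P(S)>0$ such that, for every sequence $h\in S$, some $r$-smooth $\phi$ satisfies
\[
\La(\Delta_hf_0,\ldots,\Delta_hf_{l-1},\phi,\Delta_hf_{l+1},\ldots,\Delta_hf_k)\neq0 .
\]
\end{lemma}

\begin{proof}
The hypothesis says that $\lim\E_h\int\phi_h\,\Delta_hD_l>0$. Here $h$ has covariances $\Sigma_1,\ldots,\Sigma_m$, and $\phi_h$ is the convolution of $\Delta_hD_l$ with the Gaussian of covariance $r^2I$. The functions $\phi_h$ are $1$-bounded and uniformly $r$-smooth.

Write the factor $D_l(x+h_1+\cdots+h_m)$ as an integral over $u$. Every other factor of $\Delta_hD_l(x)$ is independent of some component of $h$. Apply \eqref{box} for fixed $x$ and $u$, and then integrate. We obtain a positive lower bound for the average over $h^0,h^1$ of $\La_1$, evaluated at $\prod_\omega\phi_{h^\omega}$ in position $l$ and at $T_{h_1^0+\cdots+h_m^0}\Delta_{h^1-h^0}f_j$ in each position $j\neq l$. Translate $x$ and put $h=h^1-h^0$.
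\end{proof}

\begin{proof}[Proof of Proposition \ref{coarse}(1)]
By approximation, assume that $f_j\in\sZ_{r,m}$ for $j\neq i,i'$. We show that $\La\neq0$ implies $f_i\not\perp\sZ_{r^2}$, by induction on the number of these $f_j$ that are not $r$-smooth.

Suppose first that all of them are $r$-smooth, and normalize $a_{i'}=0$. Replace $u$ by $u+v$, with $v$ uniform in $[0,r^2]$. The smooth factors change by $o(1)$, so by the Cauchy--Schwarz inequality
\[
\La^2\leq\lim\sum_\xi|\widehat{f_i}(\xi)|^2\int_0^1\bigl|\E_ve(a_i\xi\cdot\g(u+v))\bigr|^2du .
\]
Fix $\kappa>0$ and integrate by parts in $v$ where $|\xi\cdot\g'(u)|\geq\kappa|\xi|$. By \eqref{curv}, the integral over $u$ is $O(\kappa+(\kappa r^2|\xi|)^{-2})$. If $\|f_i\|_{r^2,1}=0$, then $\sum_{|\xi|\leq Cr^{-2}}|\widehat{f_i}(\xi)|^2\to0$ for every constant $C$. Hence $\La=0$.

Now suppose that some $f_l$ with $l\neq i,i'$ is not $r$-smooth. Since $\langle f_l,D_l\rangle\neq0$ and $f_l\in\sZ_{r,m}$, we have $\|D_l\|_{r,m}>0$. By Lemma \ref{inter} and the induction hypothesis, $\Delta_hf_i\not\perp\sZ_{r^2}$ for every sequence $h\in S$. Lemma \ref{select} gives $\|f_i\|_{r^{[m-1]},(r^2)^{[q]}}>0$ for some $q$. Therefore $\|f_i\|_{r^2,m-1+q}>0$.
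\end{proof}

\subsection{Linearizing the curve.}
Let $\Sigma(u)=R^2\g'(u)\g'(u)^{\mathsf T}$. The next lemma is a concatenation result in the sense of Tao and Ziegler \cite{TZ}. We prove it by the method of Kuca \cite{Kuca}.

\begin{lemma}\label{concat}
If $m\geq1$ and $\lim\int_0^1\|f\|_{\Sigma(u)^{[m]}}\,du>0$, then $f\not\perp\sZ_R$.
\end{lemma}

\begin{proof}
Let $D^u=\E_h\prod_{\omega\neq0}T_{\omega\cdot h}f$, where $h$ has covariances $\Sigma(u)^{[m]}$. The function $f$ correlates with $\int D^u\,du$, so
\[
\lim\iint\Bigl(\int D^uD^{u'}\Bigr)\,du\,du'>0 .
\]
Fix the last Gaussian variable in each of $D^u$ and $D^{u'}$, and call these $w$ and $w'$. If $m\geq2$, what remains has the form of the left side of \eqref{GCS} for the list $\Sigma(u)^{[m-1]},\Sigma(u')^{[m-1]}$, with $T_wf\cdot T_{w'}f$ at the vertex $0$. If $m=1$, it is the integral of that product. In either case, since $w-w'$ has covariance $\Sigma(u)+\Sigma(u')$,
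\[
\lim\iint\|f\|_{\Sigma(u)^{[m-1]},\,\Sigma(u')^{[m-1]},\,\Sigma(u)+\Sigma(u')}\,du\,du'>0 .
\]
By \eqref{curv}, $\Sigma(u)+\Sigma(u')$ dominates a constant multiple of $R^2I$ outside a set of pairs of arbitrarily small measure. So the last entry may be replaced by $R$. This finishes the case $m=1$.

For $m\geq2$ we use induction twice. First apply the case $m-1$ to $\Delta_hf$, where $h$ corresponds to the entries $\Sigma(u')^{[m-1]},R$. Lemma \ref{select}, with parameter $(u',h)$, gives $\lim\int\|f\|_{\Sigma(u')^{[m-1]},R^{[q]}}\,du'>0$ for some $q$. Then apply the case $m-1$ to $\Delta_hf$, where $h$ corresponds to $R^{[q]}$, and use Lemma \ref{select} again.
\end{proof}

\begin{lemma}\label{linear}
If $f_j$ is $r$-smooth for all $j\neq i$ and $\La(f_0,\ldots,f_k)\neq0$, then $f_i\not\perp\sZ_R$.
\end{lemma}

\begin{proof}
Normalize $a_i=0$. Replace $u$ by $u+v$, where $v=\sum_{l\neq i}v_l$ and the $v_l$ are independent centered Gaussians of variance $R^2$. With probability $1-o(1)$ we have $|v|\leq R^{9/10}$, and then $\g(u+v)=\g(u)+v\g'(u)+o(r)$. The error does not affect the smooth functions.

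Now replace $x$ by $x-\sum_la_lv_l\g'(u)$. For $j\neq i$, the factor involving $f_j$ no longer depends on $v_j$. So \eqref{box} gives $\lim\int\|f_i\|_{(2a_l^2\Sigma(u))_{l\neq i}}\,du>0$, and Lemma \ref{concat} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{coarse}(2)]
We may assume that $f_j\in\sZ_{r,m}$ for $j\neq i$. Then $D_i\in\sZ_{r,m}$, so we may replace $f_i$ by $\E(f_i|\sZ_{r,m})$. By Lemma \ref{factor}, this is still orthogonal to $\sZ_R$.

For a nonempty set $I$ of indices, call a tuple \df{$I$-admissible} if all its entries lie in $\sZ_{r,m}$, those outside $I$ are $r$-smooth, and $\La\neq0$. It suffices to prove that such a tuple has $f_i\not\perp\sZ_R$ for every $i\in I$. We use induction on $|I|$, the case $|I|=1$ being Lemma \ref{linear}.

Let $|I|\geq2$. Consider the following statement $P(t)$: for every $I$-admissible tuple and every $i\in I$, there is $q$ with $\|f_i\|_{r^{[t]},R^{[q]}}>0$. The statement $P(m)$ holds because $f_i$ is a nonzero element of $\sZ_{r,m}$. We need $P(0)$.

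Assume $P(t)$ with $t\geq1$. Take an $I$-admissible tuple and distinct $i,l\in I$. Replacing $f_l$ by $D_l$ gives another $I$-admissible tuple, since the new value of $\La$ is $\|D_l\|_2^2\neq0$. Hence $\|D_l\|_{r^{[t]},R^{[q]}}>0$ for some $q$. Apply Lemma \ref{inter}, with one of the entries $r$ placed last. The resulting tuples are $(I\setminus\{l\})$-admissible, so $\Delta_hf_i\not\perp\sZ_R$ for every sequence $h\in S$. By Lemma \ref{select}, $\|f_i\|_{r^{[t-1]},R^{[q+q']}}>0$ for some $q'$. This proves $P(t-1)$.
\end{proof}

\section{Averages on a nilmanifold.}\label{S4}

The degrees produced in Section \ref{S3} are not bounded. We remove this defect by proving:

\begin{proposition}\label{nil}
There are $s\geq2$ and $K$, depending only on $a_0,\ldots,a_k$, such that for every scale $r$, all $1$-bounded $f_0,\ldots,f_k\in\sZ_r$ and every $i$,
\[
|\La(f_0,\ldots,f_k)|\leq\|f_i\|_{r^K,s}.
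\]
\end{proposition}

\subsection{Uniform distribution.}\label{S41}
Let $\Omega=[0,1]^2\times[0,1]$, with points $p=(y,v)$. Fix sequences $u\in[0,1]$ and $\rho$, where either $\rho$ is a scale, or $u=0$ and $\rho=1$. A sequence of functions on $\Omega$ is \df{regular} if it is polynomial in $y$ of bounded degree, with coefficients of the form $\phi(u+\rho v)$. Here $\phi$ ranges over a fixed finite dimensional space $V$ of functions analytic on the domain of $\g$. Sums, products and derivatives of regular sequences are regular. The \df{size} of such a sequence is its supremum norm. A map into a nilpotent group is regular if its logarithm is, and its size is that of its logarithm.

\emph{A nonzero regular sequence, divided by its size, converges with all its derivatives to a nonzero analytic function.} This is clear for $\rho=1$. Suppose that $\rho$ is a scale. The Wronskian of a basis of $V$ has zeros of bounded order on $[0,1]$. So there is $N$ such that no nonzero $\phi\in V$ vanishes to order $N$ at a point of $[0,1]$. By compactness, the Taylor polynomial of $\phi(u+\rho v)$ of degree less than $N$ in $v$ has size at least $c\rho^{N-1}\|\phi\|$. The remainder and each of its derivatives are $O(\rho^N\|\phi\|)$. The claim follows. In particular, differentiation increases size by at most a constant factor.

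The next lemma is a variant of the equidistribution theorems in \cite{Shah,KSS}. We deduce it from the theorem of Green \cite{AGH}: the flow $\exp(tX)$ on a nilmanifold is uniquely ergodic if no character vanishes at $X$.

\begin{lemma}\label{equi}
Let $H/\G$ be a nilmanifold and let $h\colon\Omega\to H$ be regular. Suppose that $\zeta(h)-\zeta(h(0))$ is unbounded for every character $\zeta$ of $H$. Then for every continuous $F$,
\[
\lim\int_\Omega F(p,h(p)\G)\,dp=\int_\Omega\int_{H/\G}F(p,z)\,dz\,dp .
\]
\end{lemma}

\begin{proof}
We use induction on $\dim H$, the trivial group being clear. Disintegrate the limiting measure over $\Omega$ into measures $\mu_p$. By induction, for almost every $p$, the measure $\mu_p$ projects to Haar measure modulo every nontrivial normal rational subgroup. This applies in particular to the center $C$.

For some coordinate derivative $\partial$, the regular map $X_n=(\partial h)h^{-1}$ into $\fh$ is unbounded, since $\zeta(X_n)=\partial\zeta(h)$. After division by its size, it converges to an analytic map $X(p)$ that is nonzero almost everywhere. Let $F$ be smooth and supported over the interior of $\Omega$. Divide the identity $\int\partial[F(p,h(p)\G)]\,dp=0$ by the size of $X_n$ and pass to the limit. This gives $\iint X(p)F\,d\mu_p\,dp=0$. Hence almost every $\mu_p$ is invariant under the flow $\exp(tX(p))$.

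Fix such a $p$, and let $\fn$ be the smallest rational subspace containing $\operatorname{Ad}(H)X(p)$. It is a nonzero ideal. For each proper rational subspace of $\fn$, the set of $b\in H$ for which $\operatorname{Ad}(b^{-1})X(p)$ lies in that subspace is a proper algebraic subset of $H$. It is also $C$-invariant, so its image in $H/\G$ is $\mu_p$-null. By Green's theorem, the orbit of $\mu_p$-almost every point $b\G$ is therefore uniformly distributed in $bN\G/\G$. So $\mu_p$ is $N$-invariant. Since it projects to Haar measure modulo $N$, it is Haar measure.
\end{proof}

This gives a factorization like that of \cite{GT}, with no periodic part.

\begin{lemma}\label{fact}
Let $G/\G$ be a nilmanifold and let $g\colon\Omega\to G$ be regular with $g(0)$ bounded. Let $H$ be a rational subgroup of least dimension for which $\epsilon=\sigma_H(g)$ is bounded. Then $h=\epsilon^{-1}g$ takes values in $H$, $h(0)$ is bounded, and $h$ satisfies the hypothesis of Lemma \ref{equi}.
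\end{lemma}

\begin{proof}
The first two assertions are clear. If the third fails, then $\zeta(h)$ is bounded for some character $\zeta$. Then $g$ stays in a compact subset of $G/\ker\zeta$, which contradicts minimality.
\end{proof}

\subsection{Isolating one term of a sum.}
\begin{lemma}\label{elim}
There are $N_0$ and $N$, depending only on $a_0,\ldots,a_k$, with the following property. Let $\phi_0,\ldots,\phi_k$ be smooth functions and let $\Phi(x,u)=\sum_j\phi_j(x+a_j\g(u))$. Then for all $i$, all $|\beta|=N_0$, and all $u\in[0,1]$,
\[
|(\partial^\beta\phi_i)(x+a_i\g(u))|\leq C_\g\max_{|\alpha|\leq N}|\partial^\alpha\Phi(x,u)| .
\]
\end{lemma}

\begin{proof}
Put $z(v)=\xi\cdot(\g(u+v)-\g(u))$. For $0\leq n\leq2k$, let $B_{nj}(\xi)=\partial_v^ne^{a_jz(v)}|_{v=0}$. Then
\[
\partial_u^n\Phi=\sum_j(B_{nj}(\nabla)\phi_j)(x+a_j\g(u)).
\]
The $B_{nj}$ are polynomials in $\xi$ and in $\g'(u),\ldots,\g^{(2k)}(u)$. Regard all of these as complex indeterminates, and put $w=\det(\g',\g'')$.

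If $w\xi\neq0$, then $z$ vanishes to order $1$ or $2$ at $v=0$. A nontrivial sum $\sum_jc_je^{a_jz}$ vanishes to order at most $k$ in $z$, and so to order at most $2k$ in $v$. Hence the matrix $(B_{nj})$ has rank $k+1$ whenever $w\xi\neq0$. By the Nullstellensatz there is $N_0$ such that $w^{N_0}\xi^\beta$ lies in the ideal of maximal minors whenever $|\beta|=N_0$. Cramer's rule then gives polynomials $c_n$ with $\sum_nc_nB_{nj}=\delta_{ij}w^{N_0}\xi^\beta$. Therefore
\[
w^{N_0}(\partial^\beta\phi_i)(x+a_i\g(u))=\sum_nc_n(\nabla_x)\partial_u^n\Phi . \qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{nil}.}
We may take $i=0$ and $a_0=0$. By Lemma \ref{inverse} and approximation, we may assume that each $f_j$ is a $1$-bounded local nilsequence of mesh comparable to $r$, built on a nilmanifold $G_j^*/\G_j^*$. A quantity is \df{absolute} if it depends only on $a_0,\ldots,a_k$. In particular, it does not depend on these nilmanifolds or on the degrees of the polynomial maps.

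\medskip\noindent\emph{Step 1: Localization.}
Put $\rho=r^2$ and
\[
I(x,u)=\int_\Omega\prod_jf_j\bigl(x+\rho y+a_j\g(u+\rho v)\bigr)\,dp ,
\]
so that $\La=\lim\iint I\,dx\,du$. For $z\in\T^2$, write $f_j(z+\rho y)=F(g_{j,z}(y)\G_j^*)$, as long as $z+\rho y$ stays in the grid square of $z$. We normalize $g_{j,z}(0)$ to lie in a fixed bounded Borel fundamental domain.

For each $j$, each rational subgroup $L\subseteq G_j^*$ and each character $\zeta$ of $L$, define the polynomial
\[
\alpha_z=\zeta(h)-\zeta(h(0)),\qquad\text{where }h=\sigma_L(g_{j,z})^{-1}g_{j,z}.
\]
Its degree is bounded, and $\alpha_z(0)=0$. Put $x_j=x+a_j\g(u)$. The pair $(x_j,u)$ is uniformly distributed on $\T^2\times[0,1]$. So by \eqref{curv}, the inequality
\begin{equation}\label{generic}
\|\g'(u)\cdot\nabla\alpha_{x_j}\|\geq\kappa\|\alpha_{x_j}\|
\end{equation}
fails on a set of $(x,u)$ of measure $O_{j,L,\zeta}(\kappa)$. The norms here are suprema over $[0,1]^2$.

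There are countably many triples $(j,L,\zeta)$. Given $\ve>0$, we can therefore choose a constant $\kappa>0$ for each triple so that all the inequalities \eqref{generic} hold on a set $S$ of measure at least $1-\ve$. We may also require that on $S$ no $x_j$ is within $r^{3/2}$ of a grid line. Until the last paragraph of the proof, fix a sequence $(x,u)\in S$.

\medskip\noindent\emph{Step 2: The orbit closure.}
Apply Lemma \ref{fact} to $g_{j,x_j}$. We obtain a rational subgroup $G_j$, with lattice $\G_j=G_j\cap\G_j^*$, and a polynomial map $h_j$ into $G_j$. The bounded factor converges, so there is a continuous $1$-bounded $F_j$ with
\[
f_j(x_j+\rho y)=F_j(y,h_j(y)\G_j)+o(1)
\]
on bounded sets of $y$. Put $\tau=\lim\g'(u)$ and
\[
y_j(p)=y+a_j\rho^{-1}\bigl(\g(u+\rho v)-\g(u)\bigr),\qquad \bar y_j(p)=\lim y_j(p)=y+a_jv\tau .
\]
Let $G=\prod G_j$ and $\G=\prod\G_j$. Apply Lemma \ref{fact} to the regular map $\mathbf h=(h_j(y_j(p)))_j$. This gives $\mathbf h=\epsilon\,\mathbf h'$, where $\epsilon$ is bounded, with limit $\bar\epsilon$, and $\mathbf h'$ is uniformly distributed in $H/(H\cap\G)$.

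\emph{For $j\neq l$, the projection $H\to G_j\times G_l$ is onto.} If not, a character $(\zeta_j,\zeta_l)$ of $G_j\times G_l$ vanishes on the image. Then $\alpha(y_j(p))+\beta(y_l(p))$ is bounded, where $\alpha=\zeta_j(h_j)-\zeta_j(h_j(0))$ and $\beta$ is defined likewise. By Lemma \ref{fact}, at least one of $\alpha,\beta$ is unbounded. Say $\|\alpha\|\geq\|\beta\|$. Dividing by $\|\alpha\|$ and taking limits gives polynomials with
\[
\bar\alpha(y+a_jv\tau)+\bar\beta(y+a_lv\tau)=0 .
\]
Hence $\tau\cdot\nabla\bar\alpha=0$, contrary to \eqref{generic}.

Let $H^l$ be the kernel of $H\to G_l$. It projects onto $G_j$ for every $j\neq l$. Given $k$ elements of $\fg_j$, lift one to each of the $k$ algebras $\fh^l$ with $l\neq j$. The iterated bracket of these lifts vanishes in every coordinate except the $j$th. Therefore $G^{(k)}\subseteq H$.

Let $\nu$ be Haar measure on $H^0/(H^0\cap\G)$. For $b\in H$ define
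\begin{equation}\label{Psi}
\Psi(p,b_0)=\int\prod_{j=1}^kF_j\bigl(\bar y_j(p),\bar\epsilon_j(p)b_jz_j\bigr)\,d\nu(z).
\end{equation}
The right side depends on $b$ only through its coordinate $b_0\in G_0$. The function $\Psi$ is continuous, and is invariant under right multiplication by a lattice of $G_0$. It is also invariant under right multiplication by any $c\in G_0$ with $(c,1,\ldots,1)\in H$. The factor involving $F_0$ is constant along $H^0$, so Lemma \ref{equi} gives
\begin{equation}\label{reduce}
\lim I(x,u)=\lim\int_\Omega f_0(x+\rho y)\,\Psi\bigl(p,\epsilon_0(p)^{-1}h_0(y)\bigr)\,dp .
\end{equation}

The function $\Psi$ is $G_0^{(k)}$-invariant. It does not change if each $F_j$ with $j\geq1$ is averaged along $G_j^{(k)}$. In studying $\Psi$ we may therefore divide all groups by $G^{(k)}$. From now on, $G$ has nilpotency class less than $k$.

\medskip\noindent\emph{Step 3: Lowering the degree.}
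Call a regular map \df{moderate} if its size is $O(\rho^{-C})$ with $C$ absolute. The implied constant is unrestricted. Say that it has \df{low degree} if its degree in $y$ has an absolute bound. Since the class is less than $k$, both properties are preserved by products, inverses and the maps $\sigma_L$.

We claim that for $t=1,\ldots,k$ there are ideals $\fa_j\subseteq\fg_j$, and factorizations $h_j=e_jq_j$ into polynomial maps, such that
\begin{enumerate}
\item[(a)] $\fa=\bigoplus_j\fa_j$ is contained in $\fh+\fg^{(t)}$;
\item[(b)] $e_j$ is moderate, and $\log q_j$ has low degree modulo $\fa_j$.
\end{enumerate}
For $t=1$ take $\fa=\fg$ and $e_j=1$. Suppose that the claim holds for some $t<k$, and let $A=\exp\fa$. Then $\mathbf q=(q_j(y_j(p)))_j$ equals $\mathbf m\mathbf h'$ with $\mathbf m$ moderate. Put
\[
\mathbf m'=\sigma_{HA}(\mathbf q)=\sigma_{HA}(\mathbf m).
\]
This map is moderate. It also has low degree, because it depends only on $\mathbf q$ modulo $A$.

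Let $\pi$ be the linear projection of $\fg$ modulo $\fh+[\fg,\fa]$. By the Baker--Campbell--Hausdorff formula, $\pi\circ\log$ is a homomorphism on $HA$, and it vanishes on $H$. So
\[
\pi\log(\mathbf m'^{-1}\mathbf q)=\pi\log(\mathbf m'^{-1}\mathbf m)
\]
is moderate. The same formula shows that $\pi\log(\mathbf m'^{-1}\mathbf q)-\pi\log\mathbf q$ has low degree, since $\pi$ kills every bracket that involves an element of $\fa$. Thus
\[
\pi\log\mathbf q=\sum_j\pi\log q_j(y_j(p))
\]
is the sum of a moderate map and a map of low degree.

Choose an absolute $M$ larger than this degree and than the degrees in (b). Differentiate $M$ times in $y$. The result is moderate, and so are its derivatives. Now apply Lemma \ref{elim} at $v=0$. Undoing the rescaling costs a factor of at most $\rho^{-N}$. We find that all derivatives of $\pi\log q_j$ of order $M+N_0$ are moderate.

Let $Y_j$ be the sum of the terms of $\log q_j$ of degree at least $M+N_0$. Then $Y_j$ takes values in $\fa_j$, and $\pi Y_j$ is moderate. Put $\fa_j'=\fa_j\cap\ker\pi$. This is an ideal, since it contains $[\fg_j,\fa_j]$. Let $Y_j'$ be the component of $Y_j$ in a fixed complement of $\fa_j'$ in $\fa_j$. The map $\pi$ is injective on that complement, so $Y_j'$ is moderate. Moreover,
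\[
\log\bigl(\exp(-Y_j')q_j\bigr)\equiv\log q_j-Y_j\pmod{\fa_j'} .
\]
Hence (b) holds for $\fa_j'$, with the factors $e_j\exp(Y_j')$ and $\exp(-Y_j')q_j$.

Since $\fh$ projects onto each $\fg_j$, we have $[\fg,\fa]=[\fh,\fa]\subseteq\fh+\fg^{(t+1)}$. Thus $\fa'\subseteq\fh+[\fg,\fa]\subseteq\fh+\fg^{(t+1)}$, and the claim follows. For $t=k$ it gives $\fa\subseteq\fh$. In particular, $\Psi$ is invariant under $\exp\fa_0$.

\medskip\noindent\emph{Step 4: Conclusion.}
The map $b(p)=\epsilon_0(p)^{-1}e_0(y)$ is moderate. So there is an absolute $C$ such that $b(y+y',v)\,b(y,v)^{-1}\to1$ uniformly for $y'\in[0,\rho^C]^2$. In \eqref{reduce}, replace $y$ by $y+y'$ and average over such $y'$. Up to $o(1)$, the factor $\Psi$ becomes
\[
W_p(y')=\Psi\bigl(p,b(p)q_0(y+y')\bigr)=\Psi(p,q(y')).
\]
Here $q$ is a polynomial map into $G_0$, depending on $p$, of absolutely bounded degree. It is obtained by discarding the $\fa_0$-component of the logarithm.

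Choose linear right inverses of the projections $\fh\to\fg_0$ and $\fh^j\to\fg_0$ for $j\geq1$. Applying them to $\log q$ gives lifts $\tilde q$ and $\tilde q^{\,j}$ of $q$, with values in $H$ and $H^j$. Then $p_j=(\tilde q^{\,j})^{-1}\tilde q$ has absolutely bounded degree. It takes values in $H^0$ and has the same $j$th coordinate as $\tilde q$. So by \eqref{Psi},
\[
W_p(y')=\int\prod_{j=1}^k\phi_j(p_j(y')z)\,d\nu(z)
\]
for continuous $1$-bounded functions $\phi_j$ on $H^0/(H^0\cap\G)$.

We now apply Lemma \ref{pet}. Put $B=[0,\rho^{C+1}]^2$ and $r'=\rho^{C+2}$. There is an absolute $m\geq1$ such that $\lim|I(x,u)|^{2^m}\leq\lim J(x)$, where
\[
J(x)=\int_{[0,1]^2}\E_h\bigl|\E_{w\in B}\Delta_hf_0(x+\rho y+w)\bigr|\,dy
\]
and $h$ has covariances $r'^{[m]}$.

This holds for every sequence $(x,u)\in S$. Hence $|I|^{2^m}\leq J+o(1)$ uniformly on $S$. Integrating and letting $\ve\to0$ gives $|\La|^{2^m}\leq\lim\int J$. Finally, $r'$ is negligible compared with the side of $B$. So for $1$-bounded $g$ we have $\|\E_{w\in B}T_wg\|_2\leq\|g\|_{r',1}+o(1)$. By the Cauchy--Schwarz inequality, $\lim\int J\leq\|f_0\|_{r',m+1}^{2^m}$. This proves the proposition, with $s=m+1$ and $K=2C+4$. \qed

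\section{Averages are controlled by a Gowers norm.}\label{S5}

Let $s$ and $K$ be as in Proposition \ref{nil}.

\begin{corollary}\label{key}
Suppose that $f_0,\ldots,f_k$ are $1$-bounded and that all but at most two of them lie in $\sZ_r$. Then $|\La(f_0,\ldots,f_k)|\leq\|f_i\|_{\sqrt r,s}$ for every $i$.
\end{corollary}

\begin{proof}
By Proposition \ref{coarse}(1), we may project the exceptional functions onto $\sZ_{r^2}$. By repeated use of Proposition \ref{coarse}(2), we may then project all the functions onto $\sZ_{r^\theta}$, for a constant $\theta>0$ with $K\theta\leq1/2$. These projections do not increase any seminorm, by Lemma \ref{factor}. Now apply Proposition \ref{nil}.
\end{proof}

\begin{proposition}\label{mart}
Let $r_0$ be any scale. Then $\La(f_0,\ldots,f_k)$ is unchanged if every $f_j$ is replaced by $\E(f_j|\sZ_{r_0,s})$.
\end{proposition}

\begin{proof}
Take the $f_j$ to be $1$-bounded. For scales $r\leq r_0$, put
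\[
f_j^r=\E(f_j|\sZ_{r,s}),\qquad \mathcal E(r)=\sum_j\|f_j^r\|_2^2,\qquad \psi(r)=\La(f_0^r,\ldots,f_k^r).
\]
Since $f_j^r=f_j$ for all sufficiently small $r$, it suffices to show that $\psi$ is constant.

\emph{Small increments.} Let $r'\leq r$. Put $d_j=f_j^{r'}-f_j^r$ and $\delta=\mathcal E(r')-\mathcal E(r)=\sum_j\|d_j\|_2^2$. Expand $\psi(r')-\psi(r)$ by multilinearity. Since $\|d_j\|_{\sqrt r,s}\leq\|d_j\|_{r,s}=0$, Corollary \ref{key} shows that every term with one or two factors $d_j$ vanishes.

Consider a term containing three factors $d_i,d_j,d_l$. By \eqref{curv} and the Sobolev inequality, averaging along a fixed dilate of $\g$ maps $L^2(\T^2)$ into $H^{1/2}\subset L^4(\T^2)$. Since the $d$'s are bounded by $2$, the Cauchy--Schwarz inequality bounds the term by a constant multiple of
\[
\|d_l\|_2\Bigl(\lim\iint d_i^2(x+a_i\g(u))\,d_j^2(x+a_j\g(u))\,du\,dx\Bigr)^{1/2}\leq C\delta^{1/2}\bigl(\|d_i^2\|_{4/3}\|d_j^2\|_2\bigr)^{1/2}\leq C'\delta^{9/8}.
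\]
Let $X\subset\R$ be the closure of the range of $\mathcal E$. We conclude that $\psi=\chi\circ\mathcal E$ for a function $\chi$ on $X$ satisfying
\begin{equation}\label{holder}
|\chi(t)-\chi(t')|\leq C|t-t'|^{9/8}.
\end{equation}

\emph{Jumps.} Let $(\alpha,\beta)$ be a bounded component of $\R\setminus X$. We claim that $\chi(\alpha)=\chi(\beta)$. Call a scale $r\leq r_0$ coarse if $\mathcal E(r)\leq\alpha$, and fine otherwise. The functions $f_j^r$ converge in $L^2$ to some $f_j^-$ as $\mathcal E(r)\to\alpha$ through coarse scales. They converge to some $f_j^+$ as $\mathcal E(r)\to\beta$ through fine scales. Both limits lie in $\sZ_{r,s}$ for every fine $r$. The $1$-bounded function $g=(f_j^+-f_j^-)/2$ satisfies $\|g\|_{r,s}=0$ for every coarse $r$.

Given $\ve>0$, let $t_n=\inf\{t>0\colon\|g_n\|_{t,s}\leq\ve\}$. Every coarse scale is at least $(t_n)$. If $t_n>0$ along the ultrafilter, then $r=(t_n^{3/2})$ is a fine scale with $\sqrt r>t_n$. Otherwise let $r$ be any fine scale. In both cases $\|g\|_{\sqrt r,s}\leq\ve$. By Corollary \ref{key}, replacing $f_j^+$ by $f_j^-$ changes $\La$ by at most $2\ve$, whichever of $f_l^\pm$ occupy the other positions. As $\ve$ is arbitrary, the claim follows.

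Finally, let $\delta>0$. We can pass between any two points of $X$ by finitely many monotone steps within $X$, each of which either crosses a single component of the complement or has length at most $\delta$. By \eqref{holder} and the claim, $\chi$ changes by $O(\delta^{1/8})$ in total. Hence $\chi$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
If the theorem fails, there are sequences $f_0,\ldots,f_k$ with $\|f_i\|_{U^s}\to0$ for some $i$, whose averages stay away from $0$. Rescale the functions and the arc by a constant, so that the integral becomes $\La_1$ for the periodic extensions. This does not affect $s$. By \eqref{gauss}, $\|f_i\|_{t,s}\to0$ for each fixed $t>0$. Hence $\|f_i\|_{r_0,s}=0$ for a scale $r_0$ that tends to zero slowly enough. Proposition \ref{mart} gives $\La=0$, a contradiction.
\end{proof}

\section{Computation of the limit.}\label{S6}

We now prove Theorem \ref{T2}. The assumption of $k$-independence enters only through the following lemma.

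\begin{lemma}\label{homog}
Let $\g$ be a $k$-independent curved arc and let $t>0$. Let $\Phi(x,y)=\sum_j\phi_j(x+a_jy)$ be a nonzero homogeneous polynomial of positive degree on $\R^2\times\R^2$. Then $\Phi(x,t\g(u))$ is not constant.
\end{lemma}

\begin{proof}
Suppose that it is constant. The coefficient of each nonconstant monomial in $x$ is a homogeneous polynomial in $y$ that vanishes on $\g$. It vanishes on the cone over $\g$, which has nonempty interior, so it is zero. Thus $\Phi$ depends only on $y$. For each $w\in\R^2$, the operator $\prod_j(w\cdot\nabla_y-a_jw\cdot\nabla_x)$ kills $\Phi$. Hence $(w\cdot\nabla_y)^{k+1}\Phi=0$, and $\Phi$ has degree at most $k$. This contradicts $k$-independence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Suppose that the theorem fails for some $\ve$. For each $n$, take a counterexample with $M=n$. This gives $f_0,\ldots,f_k\in\sL$ and numbers $\la_1<\cdots<\la_n$. Let $\delta=\ve/(4k+8)$. We will find a sequence of indices $i$ such that
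\begin{equation}\label{goal}
\lim\bigl|\La_{t\la_i}(f_0,\ldots,f_k)-\La_{\la_i}(f_0,\ldots,f_k)\bigr|\leq2(k+1)\delta
\end{equation}
for every sequence $t\in[\delta,1]$. The bound is then uniform in $t$, and integrating over $t$ gives a contradiction.

\medskip\noindent\emph{Reduction to nilsequences.}
For a sequence of indices $I\to\infty$, let $\sN(I)$ be the algebra of local nilsequences with mesh in $(\la_I/2,\la_I]$. These algebras form a chain, so the closure $\sN$ of their union is a factor.

Let $i\to\infty$ and $t\in[\delta,1]$ be any sequences. The function $g=f_j-\E(f_j|\sN)$ is orthogonal to $\sN(i)$. By Lemma \ref{inverse}, $\E_Q\|g\|_{U^s(Q)}\to0$ over the corresponding grid. Write $g=\sum_Qg1_Q$, and apply Theorem \ref{T1} to each term after rescaling by $t\la_i$. This shows that $\La_{t\la_i}\to0$ when $g$ is placed in position $j$. So each $f_j$ may be replaced by $\E(f_j|\sN)$.

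Choose $I\to\infty$ and $1$-bounded $f_j'\in\sN(I)$ with $\|\E(f_j|\sN)-f_j'\|_2\leq\delta$ for all $j$. To prove \eqref{goal}, it suffices to find $i\to\infty$ such that $\lim\La_{t\la_i}(f_0',\ldots,f_k')$ does not depend on the sequence $t\in[\delta,1]$.

\medskip\noindent\emph{A factorization that does not depend on the scale.}
Let $f_j'$ be built on $G_j/\G_j$, and put $G=\prod G_j$ and $\G=\prod\G_j$. For a rational subgroup $H\subseteq G$, let $\mathcal V(H)$ be the group of $H$-valued maps of the form
\[
(x,y)\mapsto\bigl(\exp\phi_j(x+a_jy)\bigr)_j ,
\]
where each $\phi_j$ is a polynomial with $\phi_j(0)=0$. The logarithms of these maps form a vector space spanned by homogeneous elements. For each character $\zeta$ of $H$, fix a linear, degree preserving right inverse $\Pi_\zeta$ of the map $Y\mapsto\zeta(Y)$ from this space onto its image.

For $z\in\T^2$, and as long as the points stay in the grid square of $z$, we can write
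\[
\prod_jf_j'(z+x+a_jy)=F_z\bigl(b_z\,\mathbf h_0(x,y)\G\bigr).
\]
Here $\mathbf h_0\in\mathcal V(G)$ depends on $z$ and has bounded degree. The element $b_z$ lies in a fixed bounded fundamental domain, and $F_z$ lies in a fixed finite set of continuous functions.

A \df{chain} is a list $\zeta_1,\ldots,\zeta_l$, where $H_0=G$, $\zeta_m$ is a character of $H_{m-1}$, and $H_m=\ker\zeta_m$. Along a chain, define
\[
\Phi_m=\zeta_m(\mathbf h_{m-1}),\qquad \mathbf h_m=\exp(-\Pi_{\zeta_m}\Phi_m)\,\mathbf h_{m-1}\in\mathcal V(H_m).
\]
Each $\Phi_m$ is a polynomial of the form $\sum_j\phi_j(x+a_jy)$ that vanishes at the origin. Its degree is bounded by a constant depending on the chain.

\medskip\noindent\emph{Choice of the scale.}
Fix $z$ and a nonempty chain. For $q\geq1$, let $w_q$ be the supremum on the unit ball of the homogeneous part of $\Phi_l$ of degree $q$, and put $w_0=1$. Say that $(z,i)$ is \df{$N$-separated} for the chain if no two of the nonzero numbers $w_q\la_i^q$ have ratio in $[1/N,N]$. Since $\la_{i+1}\geq2\la_i$, this fails for only $O(\log N)$ indices $i$, with a constant depending only on the chain.

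Enumerate the chains, and let $N\to\infty$ slowly enough. Averaging over indices in $[I/3,2I/3]$, we find $i$ in this range and a set $S\subseteq\T^2$ of measure $1-o(1)$, such that $(z,i)$ is $N$-separated for the first $N$ chains whenever $z\in S$. Put $\la=\la_i$. Since $\la=o(\la_I)$, we may also assume that the distance from $S$ to the grid lines, divided by $\la$, tends to infinity.

Fix a sequence $z\in S$. For each nonempty chain, separation leaves two possibilities. Either $\Phi_l(\la x,\la y)\to0$, or this polynomial is unbounded and converges, after normalization, to a nonzero homogeneous polynomial of positive degree.

\medskip\noindent\emph{The limit.}
Take a maximal chain, possibly empty, along which the first possibility holds at every stage. Write $H=H_l$ and $\mathbf h=\mathbf h_l$. The maps $\Pi_\zeta$ are linear and preserve degree, so
\[
\mathbf h_0(\la x,\la y)\,\mathbf h(\la x,\la y)^{-1}\to1
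\]
uniformly on bounded sets. By maximality, the second possibility holds for $\zeta(\mathbf h)$ for every character $\zeta$ of $H$.

Let $t\in[\delta,1]$ be any sequence. By Lemma \ref{homog}, the oscillation of $\zeta(\mathbf h(\la x,\la t\g(u)))$ over $(x,u)\in\Omega$ is unbounded. Lemma \ref{equi}, in the case $\rho=1$, now gives
\[
\lim\int_\Omega\prod_jf_j'\bigl(z+\la x+a_jt\la\g(u)\bigr)\,dx\,du=\int_{H/(H\cap\G)}F(bw)\,dw ,
\]
where $F$ and $b$ are the limits of $F_z$ and $b_z$. The right side does not depend on $t$.

This holds for every sequence $z\in S$. So the integrals for $t$ and for $1$ differ by $o(1)$ uniformly on $S$. Integrating over $z$ shows that $\lim\La_{t\la}(f_0',\ldots,f_k')=\lim\La_\la(f_0',\ldots,f_k')$, as required.
\end{proof}

\section{Lower bounds.}\label{S7}

From now on $a_j=j$, and no ultrafilter is used. We need the following form of the averaging argument of Varnavides \cite{Var}.

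\begin{lemma}\label{varn}
For each $\alpha>0$ there is $c>0$ such that $\int_0^1\La_{t\la}(1_A,\ldots,1_A)\,dt\geq c$ for all $\la>0$ and all $A\subseteq\T^2$ with $|A|\geq\alpha$.
\end{lemma}

\begin{proof}
By Szemer\'edi's theorem \cite{Sz}, there is $N$ such that every subset of $\{1,\ldots,N\}$ of density at least $\alpha/2$ contains a progression with $k+1$ terms. Put $C(y)=\int\prod_j1_A(x+jy)\,dx$. For every $y$, the set $\{n\leq N\colon x+ny\in A\}$ has density at least $\alpha/2$ for a set of $x$ of measure at least $\alpha/2$. Hence
\[
N\sum_{q=1}^NC(qy)\geq\alpha/2 .
\]
Take $y=t\la\g(u)$ and integrate over $0\leq t\leq1/N$. This gives $\int_0^1C(t\la\g(u))\,dt\geq\alpha/(2N^3)$. Now integrate over $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
For $1\leq m\leq k$, the function $(y,w)\mapsto(w\cdot\nabla)^{m+1}\|y\|^m$ is analytic on $O\times\R^d$ and is not identically zero. Choose a pair $(y_0,w)$ at which none of these $k$ functions vanishes. The case $m=1$ shows that $y_0$ and $w$ are linearly independent.

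Use $y_0$ and $w$ as a basis of the plane that they span. In these coordinates put
\[
n(u)=\|y_0+uw\|,\qquad \g(u)=(1,u)/n(u).
\]
Then $\|\g(u)\|=1$ and $\det(\g',\g'')=n''/n^3$. So on a short interval starting at $0$, which we rescale to $[0,1]$, the map $\g$ is a curved arc. Suppose that a nonzero homogeneous polynomial $P$ of degree $m\in\{1,\ldots,k\}$ is constant on $\g$. Then $P(1,u)$ is a nonzero multiple of $n(u)^m$, contradicting $(n^m)^{(m+1)}(0)\neq0$. Thus $\g$ is $k$-independent.

Let $c$ be the constant of Lemma \ref{varn} for density $\alpha/2$. Let $M$ be given by Theorem \ref{T2} for $\ve=c/2$. Suppose that the set of missing gaps of $E$ meets $2M$ dyadic intervals. Then it contains numbers $\la_1<\cdots<\la_M$ with $\la_{i+1}\geq2\la_i$.

We may assume that $E$ is Borel. Complete $y_0,w$ to a basis of $\R^d$, and tile large cubes by the corresponding parallelepipeds. By Fubini's theorem, for every $L$ there is a translate of $[0,L]y_0+[0,L]w$ in which $E$ has relative area at least $\alpha/2$. Identify this parallelogram with $\T^2$, and let $A$ be the image of $E$.

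Any progression in $A$ with gap $(\la_i/L)\g(u)$ must wrap around the torus. Hence
\[
\La_{\la_i/L}(1_A,\ldots,1_A)=O(\la_M/L)\qquad\text{for all }i .
\]
By Theorem \ref{T2} and Lemma \ref{varn}, this quantity is at least $c/2$ for some $i$. For large $L$ this is a contradiction.

For the converse we use the construction of \cite{Bour,DKR}. Let $P_1,\ldots,P_q$ be homogeneous polynomials of degree $m$, where $1\leq m\leq k$, and put $\eta=2^{-m-2}/q$. By the pigeonhole principle, there are $\theta_1,\ldots,\theta_q$ for which
\begin{equation}\label{counter}
E=\{x\colon\operatorname{dist}(P_l(x)-\theta_l,\Z)<\eta\text{ for all }l\}
\end{equation}
has positive upper Banach density. If $x,x+y,\ldots,x+my\in E$, then taking $m$th differences shows that each $m!P_l(y)$ is within $1/(4q)$ of an integer. Take $q=1$ and $P_1=\|\cdot\|^m$. Then no $\la$ with $m!\la^m\in\frac12+\Z$ occurs as a gap.
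\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $p<\infty$, and let $O$ be the open positive orthant. Suppose that $\|y\|_p^m$ is a polynomial on $O$, for some $1\leq m\leq k$. Then
\[
(1+t^p)^{m/p}=1+\tfrac mp\,t^p+o(t^p)\qquad(t\to0^+)
\]
is a polynomial in $t>0$ of degree at most $m$. This forces $p\in\{1,\ldots,m\}$. So (2) implies (1), by Theorem \ref{T4}.

If $p\in\{1,\ldots,k\}$, use \eqref{counter} with $P_l(x)=x_l^p$ for $l=1,\ldots,d$. Then $p!\|y\|_p^p$ is within $1/4$ of an integer for every gap $y$. If $p=\infty$, use $P_l(x)=x_l$. Then $\|y\|_\infty$ is within $1/4$ of an integer. In both cases (1) fails.
\end{proof}

\appendix
\section{Appendix: The inverse theorem in the plane.}

\begin{theorem}\label{GTZ}
Let $m\geq2$ and $\eta>0$. There are constants $c>0$ and $D$, a nilmanifold $G/\G$, and a finite set $\mathcal F$ of continuous functions on $G/\G$, with the following property. If $f$ is $1$-bounded, is supported in $[0,1]^2$, and satisfies $\|f\|_{U^m}\geq\eta$, then
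\[
\int f(x)F(g(x)\G)\,dx\geq c
\]
for some $F\in\mathcal F$ and some polynomial map $g\colon\R^2\to G$ of degree at most $D$.
\end{theorem}

\begin{proof}
Green, Tao and Ziegler \cite{GTZ} proved the following. A $1$-bounded function on $\{1,\ldots,N\}$ with normalized $U^m$-norm at least $\eta'$ has correlation at least $c(m,\eta')$ with a sequence $F(a^nb\G)$. Here $G/\G$ belongs to a finite list of nilmanifolds, with $G$ connected and simply connected, and $a,b\in G$. The function $F$ is $1$-bounded, with bounded Lipschitz constant. The list and the bound depend only on $m$ and $\eta'$.

By approximation we may assume that $f$ is continuous. Sample it on $N^{-1}\Z^2$, with $N$ large, and transfer the samples to $\Z$ by the Freiman isomorphism $(n_1,n_2)\mapsto n_1+4Nn_2$. The quoted theorem shows that $f(n/N)$ correlates with $F(g(n)\G)$, where $g(y)=a^{y_1+4Ny_2}b$.

Let $P$ be the group of polynomial maps $\R^2\to G$ adapted to the lower central series. Let $\G_P$ be the lattice of those that map $\Z^2$ into $\G$; see \cite{HK}. Translations act unipotently on $P$. So $\tilde G=P\rtimes\R^2$, with the law $(p,y)(p',y')=(p\cdot p'(\cdot+y),\,y+y')$, is nilpotent and has the lattice $\tilde\G=\G_P\rtimes\Z^2$. Fix a continuous compactly supported function $\phi$ of integral $1$, and put
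\[
\tilde F(p,y)=\sum_{n\in\Z^2}\phi(y-n)F(p(n-y)\G).
\]
This is a continuous function on $\tilde G/\tilde\G$. The map $\tilde g(y)=(1,y)(g,0)$ is polynomial of bounded degree, and
\[
\tilde F(\tilde g(y))=\sum_n\phi(y-n)F(g(n)\G).
\]
Hence, for large $N$, the function $f(x)$ correlates with $\tilde F(\tilde g(Nx))$.

The functions $\tilde F$ are uniformly bounded and equicontinuous, so finitely many suffice. To finish, take real or imaginary parts with a suitable sign, and pass to the product of the finitely many nilmanifolds.
\end{proof}

\section{Appendix: A van der Corput estimate.}

The next lemma says that polynomial correlation functions are anti-uniform; compare \cite{Fra}. The proof is the induction of Bergelson \cite{Berg}, in the nilpotent form due to Leibman \cite{Leib}.

\begin{lemma}\label{pet}
For all $k$ and $D$ there is $m$ with the following property. Let $N$ be a nilpotent Lie group of class at most $k$, acting continuously on a compact space and preserving a probability measure $\nu$. Let $\phi_1,\ldots,\phi_k$ be continuous and $1$-bounded, and let $p_1,\ldots,p_k\colon\R^2\to N$ be polynomial of degree at most $D$. Put
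\[
W(y)=\int\prod_j\phi_j(p_j(y)z)\,d\nu(z).
\]
Then for every $1$-bounded $f$, every square $B$ of side $\ell$, and every $0<r\leq\ell$,
\[
|\E_{y\in B}f(y)W(y)|^{2^m}\leq\E_h|\E_{y\in B}\Delta_hf(y)|+O_m(r/\ell),
\]
where $h$ is Gaussian with covariances $r^{[m]}$.
\end{lemma}

\begin{proof}
Put $\fn_0=\fn$, and $\fn_q=\fn^{(\lceil q/D\rceil)}$ for $q\geq1$. Let $\mathcal P_t$ be the group of maps $\exp(\sum_\alpha X_\alpha y^\alpha)$ with $X_\alpha\in\fn_{|\alpha|+t}$. The groups $\mathcal P_t$ decrease, are normal in $\mathcal P_0$, and are trivial for $t>kD$. Each $p_j$ lies in $\mathcal P_0$. If $p\in\mathcal P_t$, then $p(\cdot+h)\equiv p$ modulo $\mathcal P_{t+1}$.

The \df{weight} of a finite family in $\mathcal P_0$ is the vector $(w_0,\ldots,w_{kD})$, where $w_t$ is the number of nontrivial classes of $\mathcal P_t/\mathcal P_{t+1}$ represented in the family. We order weights lexicographically.

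Use the Cauchy--Schwarz inequality in $z$ to remove the factors with $p_j=1$, and then apply van der Corput's inequality in $y$. This gives
\[
|\E_{y\in B}fW|^2\leq\E_{h_1}|\E_{y\in B}(\Delta_{h_1}f)W_{h_1}|+O(r/\ell).
\]
Here $W_{h_1}$ is a function of the same type, formed from the nontrivial maps $p_j$ and their translates $p_j(\cdot+h_1)$. The new family has the same weight and at most twice as many members.

If the new family is nonempty, choose a member $p_*$ lying in $\mathcal P_t\setminus\mathcal P_{t+1}$ with $t$ as large as possible. Substitute $z\mapsto p_*(y)^{-1}z$, which multiplies every member on the right by $p_*^{-1}$. This leaves $w_0,\ldots,w_{t-1}$ unchanged and lowers $w_t$ by one.

So the weight decreases at each step, while the size of the family at most doubles. By K\"onig's lemma, the family becomes empty after a number of steps bounded in terms of $k$ and $D$. From then on $W$ is constant, and further steps are harmless. Combining the inequalities by Jensen's inequality gives the result.
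\end{proof}

\end{document}
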